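# The irreducible representations of Kauffman bracket skein algebras at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all irreducible representations of the Kauffman bracket skein algebra of every finite type surface, at every root of unity $\zeta$ with $\zeta^4\neq1$, and we compute their dimensions. Apart from the Witten–Reshetikhin–Turaev representations, they are parametrized by a semisimple $SL_2(\mathbb C)$-representation of the surface group, labels at the punctures, and an irreducible projective representation of the stabilizer. In particular we determine the Azumaya locus.

## 1. Introduction

### 1.1 What was known

Let $\Sigma$ be a closed connected oriented surface $\bar\Sigma$ of genus $g$ with $p\ge0$ points removed. Let $\mathcal K=\mathcal K_\zeta(\Sigma)$ be its Kauffman bracket skein algebra at a root of unity $\zeta$. Bonahon and Wong set out to classify the irreducible representations of $\mathcal K$. The main results so far are these.

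- When $4\nmid\operatorname{ord}\zeta$, every irreducible representation has a *classical shadow* in the $SL_2(\mathbb C)$-character variety, and every character occurs [BW1, BW2]. The Witten–Reshetikhin–Turaev (WRT) representation of a closed surface is irreducible with trivial shadow [BW3].
- Frohman, Kania-Bartoszynska and Lê computed the center. They proved that a *generic* central character carries a unique irreducible representation [FKL1], and found its dimension [FKL2].
- The Azumaya locus contains the smooth points of the character variety, sliced along the punctures [GJS, FKL3].
- The Azumaya loci of the once-punctured torus and the four-punctured sphere were computed by Yu [Y].
- Karuo and Korinman [KK] state that, for closed surfaces and $4\nmid\operatorname{ord}\zeta$, all non-central characters are Azumaya. We show that this holds only for $g\le2$.

To my knowledge, no classification was available at the remaining characters, except for the smallest surfaces. We give one at every character.

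### 1.2 Results

Put
$$q=\zeta^2,\qquad \ell=\operatorname{ord}q,\qquad m=\operatorname{ord}q^2,\qquad \eta=q^m .$$
We assume $m\ge2$, since for $m=1$ the algebra is commutative up to signs. Either $\eta=1$ and $\ell=m$ is odd, which is the setting of Bonahon and Wong, or $\eta=-1$ and $\ell=2m$. As $\mathcal K_\zeta\cong\mathcal K_{-\zeta}$ [Ba], we may assume that $\zeta$ has order $2\ell$. Let $T_m$ be the Chebyshev polynomial, so that $T_m(x+x^{-1})=x^m+x^{-m}$.

Let $G=PSL_2(\mathbb C)$. Let $\Gamma$ be trivial if $\eta=1$, and let $\Gamma=H^1(\bar\Sigma;\pm1)$ if $\eta=-1$. For $\rho:\pi_1\Sigma\to SL_2(\mathbb C)$ put
$$S_\rho=\{\sigma\in G:\ \sigma\rho\sigma^{-1}\in\Gamma\rho\}.$$

**Labels.** A *label* for $a\in SL_2(\mathbb C)$ is one of the following.

- If $a\ne\pm1$, it is a number $z$ with $T_m(z)=\eta\operatorname{tr}a$. We then put $d=m$.
- If $a=\pm1$, it is a pair $(\omega,d)$ with $\omega=\pm1$, $1\le d\le m$ and $\omega^m\eta^{d-1}=a$. We then put $z=\omega(q^d+q^{-d})$.

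A *labelling* $\mathbf v$ of $\rho$ is a choice of label $v_i$ for each $\rho(\delta_i)$, where $\delta_1,\dots,\delta_p$ are the coherently oriented peripheral loops.

**WRT representations.** A *color* is an integer $0\le k\le m-2$, which must be even if $\eta=1$. Given colors $k_1,\dots,k_p$, the algebra $\mathcal K$ acts on the space $V_\ell(\bar\Sigma;k_1,\dots,k_p)$ of [BHMV]. If $\eta=1$ we also allow twists of these modules by $H^1(\Sigma;\pm1)$. The nonzero modules so obtained are the *WRT representations*.

**Theorem A (classification).** *To each semisimple $\rho$ with a labelling $\mathbf v$ one can attach a finite-dimensional $\mathcal K$-module $\mathcal H(\rho,\mathbf v)$, with a commuting action of a central extension $\tilde S_\rho$ of $S_\rho$. Its classical shadow is the character of $\rho$ modulo $\Gamma$, and $\delta_i$ acts on it by $-z_i$. The following is a complete list, without repetitions, of the irreducible representations of $\mathcal K$:*

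1. *the WRT representations;*
2. *the spaces $\operatorname{Hom}_{\tilde S_\rho}(\tau,\mathcal H(\rho,\mathbf v))$, where $(\rho,\mathbf v)$ is taken up to conjugation and $\Gamma$, and $\tau$ is an irreducible constituent of the $\tilde S_\rho$-module $\mathcal H(\rho,\mathbf v)$.*

To make the list explicit, write
$$[d]=\frac{x^d-x^{-d}}{x-x^{-1}},\qquad \langle f\rangle=\frac1{2m}\sum_{\xi^{2m}=1}f(\xi x),\qquad f_{\mathbf v}=\ell^g[m]^{2g-2}\prod_i[d_i].$$
On Laurent polynomials, $\langle\ \rangle$ keeps the powers of $x^{2m}$.

Suppose $\rho$ is diagonal, with $\rho(\delta_i)=\operatorname{diag}(\kappa_i,\kappa_i^{-1})$. If $\kappa_i=\pm1$, put $\lambda_i=\omega_i$. Otherwise define $\lambda_i$ by $\lambda_i+\lambda_i^{-1}=\eta z_i$ and $\lambda_i^m=\eta^{m-1}\kappa_i$. Since $\prod\kappa_i=1$, there is a unique integer $0\le s<2m$ with
$$q^s=\prod\lambda_i,\qquad s\equiv\sum(d_i-1)\pmod2 .$$

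**Theorem B (dimensions).** *Let $\mathcal H=\mathcal H(\rho,\mathbf v)$.*

**(1)** *If $\rho$ is irreducible, then $\dim\mathcal H=D:=\ell^gm^{2g-3}\prod d_i$. The pair $(\rho,\mathbf v)$ contributes:*

- *one irreducible representation, of dimension $D$, if $S_\rho=1$ (this always holds when $\eta=1$);*
- *two of dimension $D/2$ if $S_\rho=\mathbb Z/2$;*
- *four of dimension $D/4$ if $S_\rho=(\mathbb Z/2)^2$ and $\prod\omega_i=1$;*
- *one of dimension $D/2$ if $S_\rho=(\mathbb Z/2)^2$ and $\prod\omega_i=-1$.*

**(2)** *If $\rho$ is diagonal and not central, the weight spaces $\mathcal H_j$ of the diagonal torus satisfy*
$$\sum_j\dim\mathcal H_j\,x^{2mj}=\langle x^sf_{\mathbf v}\rangle .$$
*If $S_\rho$ is the torus (this always holds when $\eta=1$), the irreducible representations are the nonzero $\mathcal H_j$. Otherwise $S_\rho$ is the normalizer of the torus, $s\in\{0,m\}$, and $\mathcal H_j\cong\mathcal H_{s/m-j}$. The irreducible representations are then the nonzero $\mathcal H_j$ with $j\ge1$ and, if $s=0$, two summands of $\mathcal H_0$ of equal dimension.*

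**(3)** *If $\rho$ is central, then $S_\rho=G$, $s\in\{0,m\}$, and*
$$\sum_j\dim\mathcal H_j\,x^{2mj}=\big\langle x^s\big(f_{\mathbf v}-\nu\,(2+x^m+x^{-m})^{g-1}\big)\big\rangle,$$
*where $\nu$ is the Verlinde number*
$$\nu=\frac2m\Big(\frac\ell4\Big)^g\sum_{k=1}^{m-1}(-1)^{(k-1)s/m}\,\frac{\prod_i\sin(\pi kd_i/m)}{\sin(\pi k/m)^{2g-2+p}} .$$
*There is one irreducible representation of dimension $\dim\mathcal H_j-\dim\mathcal H_{j+1}$ for each $j\ge s/m$ for which this number is nonzero.*

In the original setting of Bonahon and Wong this reads as follows.

**Corollary C.** *Let $\Sigma$ be closed, $g\ge2$ and $\eta=1$. Put $r=\lfloor(g-1)(m-1)/m\rfloor$, and let $N_j$ be the coefficient of $x^{2mj}$ in $m^g[m]^{2g-2}$. The irreducible representations with a given shadow are:*

- *at an irreducible character, one, of dimension $m^{3g-3}$;*
- *at a reducible non-central character, exactly $2r+1$, of dimensions $N_j$ for $|j|\le r$;*
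- *at a central character, exactly $r+2$: a WRT representation of dimension $\nu$, and representations of dimensions*
$$N_j-N_{j+1}-\nu\left[\binom{2g-2}{g-1+2j}-\binom{2g-2}{g+1+2j}\right],\qquad0\le j\le r .$$

For $m=g=3$ the three lists of dimensions are $(729)$, $(108,513,108)$ and $(1,400,107)$.

**Corollary D.** *If $2g-2+p\ge3$, the Azumaya locus of $\mathcal K$ consists exactly of the central characters of those $(\rho,\mathbf v)$ for which $\rho$ is irreducible, $S_\rho=1$ and every $d_i=m$.*

For closed surfaces with $g\ge3$ and $\eta=1$, this is the smooth locus of the character variety, as Lê and Yu conjectured [LY]. It contradicts the main theorem of [KK] in these genera. That theorem is deduced from the irreducibility of representations coming from the TQFT of [BCGP]. But this TQFT takes values in $\mathbb Z$-graded spaces and degree zero maps, and its grading is the counterpart of our decomposition $\bigoplus\mathcal H_j$.

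### 1.3 Method

Let $J\subset\mathcal K$ be the ideal spanned by skeins containing the Jones–Wenzl idempotent on $m-1$ strands. The quotient $\mathcal K/J$ sees only the WRT representations. We identify $J$ with a trace ideal for the small quantum group. This converts the remaining problem into the invariant theory of the reductive group $G$.

The trace ideal idea comes from Hopf algebra theory [CFM]. Its topological form is close to the admissible skein modules of [CGP]. The use of quantum Hamiltonian reduction follows [A, BBJ, GJS].

## 2. Quantum $\mathfrak{sl}_2$

The facts in this section are standard. See [CP, DK, FGST, Lu], and [CL, GJS] for (Q3).

Let $U$ be generated by $E,F,K^{\pm1}$ with
$$KE=q^2EK,\qquad KF=q^{-2}FK,\qquad [E,F]=\frac{K-K^{-1}}{q-q^{-1}},$$
$$\Delta K=K\otimes K,\qquad\Delta E=1\otimes E+E\otimes K,\qquad\Delta F=K^{-1}\otimes F+F\otimes1 .$$
Its Casimir element is $\Omega=(q-q^{-1})^2FE+qK+q^{-1}K^{-1}$. The small quantum group is the Hopf algebra $u=U/(E^m,F^m,K^m-1)$.

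**(Q1) The category.** Let $\mathcal C$ be the category of comodules over $\mathcal O_q=\mathcal O_q(SL_2)$, that is, of integrable modules over Lusztig's divided power algebra. It is braided by
$$R=\sum R'\otimes R''=\zeta^{H\otimes H}\sum_{n\ge0}q^{n(n-1)/2}(q-q^{-1})^nE^{(n)}\otimes F^n ,$$
where $H$ is the weight. Let $L(k)$ be the simple object of highest weight $k$. We choose the ribbon structure for which $V=L(1)$ gives the Kauffman bracket. The Temperley–Lieb category is then the full subcategory on the powers of $V$.

For $k\le m-1$, the character of $L(k)$ is $[k+1]$, and $L(m+k)=L(k)\otimes L(m)$. The character of $L(m)$ is $x^m+x^{-m}$. The Steinberg module $St=L(m-1)$ is the image of the Jones–Wenzl idempotent and is projective. For $k\le m-2$, the projective cover $P(k)$ has Loewy layers $L(k),L(2m-2-k),L(k)$, and distinct such $k$ lie in distinct blocks. Projective objects are injective.

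Modulo projectives, $L(0),\dots,L(m-2)$ multiply by the $SU(2)$ fusion rules at level $m-2$. In particular $\Pi=L(m-2)$ satisfies $\Pi\cdot L(k)=L(m-2-k)$.

**(Q2) Frobenius.** Call an object *even* if its weights are even. The algebra $U$ acts on even objects through $u$, and even projectives are projective over $u$. The algebra $\mathcal O_q$ is finite over a Hopf subalgebra $\mathcal O(G)$. This identifies $G$-modules with even objects on which $u$ acts trivially. Weight $j$ of the torus of $G$ corresponds to weight $2mj$. For even $M$, the space $M^u$ is a $G$-module and $\operatorname{Hom}(\mathbf1,M)=(M^u)^G$.

Let $\Lambda\in u$ be a nonzero left integral, and let $P=St\otimes St$. The evaluation $\mathrm{ev}:P\to\mathbf1$ is a surjection from a projective $u$-module. So $\Lambda M$ is the image of $(P\otimes M)^u\to M^u$. In particular $\Lambda M$ is a $G$-submodule of $M^u$, and since $G$ is reductive,
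$$(\Lambda M)^G=\operatorname{im}\big(\operatorname{Hom}(\mathbf1,P\otimes M)\to\operatorname{Hom}(\mathbf1,M)\big).\tag{2.1}$$
For a $u$-module $X$, we have $\Lambda X=X^u$ if $X$ is projective, and $\Lambda X=0$ if $X$ is semisimple.

**(Q3) The reflection equation algebra.** For finite-dimensional $Y\in\mathcal C$, the double braiding $R_{21}R$ defines $Q_Y\in\operatorname{End}(Y)\otimes U$. The entries of these matrices span the subalgebra $\mathcal L\subset U$ generated by the entries of $Q_V$, equivalently by $K,E,KF,\Omega$. It is an algebra in $\mathcal C$ for the adjoint action, and as an object it is $\mathcal O_q$ with the coadjoint coaction. We have $\Delta\mathcal L\subset U\otimes\mathcal L$ and $U=\mathcal L[K^{-1}]$. Write $\mathcal L^+$ for the kernel of the counit.

The $2\times2$ matrix $\mathbf f=Q_{L(m)}$ has central entries and determinant $1$. Its upper left entry is $K^m$, and its off-diagonal entries are nonzero multiples of $K^mF^m$ and $E^m$. Moreover $T_m(\Omega)=\eta\operatorname{tr}\mathbf f$. The entries of $\mathbf f$ generate a copy of $\mathcal O(SL_2)$ on which $G$ acts by conjugation, and $\mathcal L$ is projective of rank $m^3$ over it.

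**(Q4) Simple $U$-modules.** If $a\in SL_2$ has $a_{11}\ne0$, the fiber of $\mathcal L$ at $a$ is a quotient $U_a$ of $U$. Its simple modules correspond to the labels for $a$. They have dimension $d$, and $\Omega$ acts by $z$. The label $(\omega,d)$ corresponds to $L(d-1)\otimes\mathbb C_\omega$, where $K$ acts on $\mathbb C_\omega$ by $\omega$.

If $\operatorname{tr}a\ne\pm2$, then $U_a$ is semisimple. In that case, tensoring $V$ with a simple module on which $\Omega=\lambda+\lambda^{-1}$ gives the eigenvalues $q^{\pm1}\lambda+q^{\mp1}\lambda^{-1}$ of $\Omega$, each with multiplicity $m$.

For a label $v$, let $\mathfrak i_v\subset\mathcal L$ be the ideal $(\Omega-z)$ if $a\ne\pm1$, and the annihilator of the simple module if $a=\pm1$. Then $U_a/\mathfrak i_v\cong\mathrm{Mat}_d(\mathbb C)$. The ideal $\mathfrak i_v$ is a subobject of $\mathcal L$. For $\omega=-1$ this follows from the case $\omega=1$ by the automorphism $Q_V\mapsto-Q_V$.

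## 3. The stated skein algebra

### 3.1 Standard properties

Remove an open disc from $\Sigma$ to get $\Sigma^\circ$. Fix a base point on its boundary and a short segment running from it into the surface. For summands $Y,Y'$ of powers of $V$, let $\mathcal S(Y,Y')$ be the Kauffman skein module of $\Sigma^\circ\times[0,1]$ with $Y$ at the bottom and $Y'$ at the top. Endpoints lie on the segment, with the leftmost tensor factor nearest the boundary. Put $\mathcal K^\circ=\mathcal S(\mathbf1,\mathbf1)$. The *stated skein algebra* is
$$A=\bigoplus_k(V^{\otimes k})^*\otimes\mathcal S(\mathbf1,V^{\otimes k})\Big/\big(\xi f\otimes t\sim\xi\otimes ft\big),\tag{3.1}$$
where $f$ runs over Temperley–Lieb morphisms.

A *standard system* presents $\Sigma^\circ$ as a boundary connected sum of $g$ one-holed tori (*handles*) and $p$ punctured discs, in any order. It includes a pair of simple generating loops $\alpha,\beta$ in each handle. These loops and the $\delta_i$ freely generate $\pi_1\Sigma^\circ$. The boundary loop is $\partial=\partial_1\cdots\partial_{g+p}$, where $\partial_j$ bounds the $j$-th piece.

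We use the following known properties [CL, BBJ, BFR, CF].

**(A1)** $A$ is an even algebra in $\mathcal C$. Every $\mathcal C$-colored ribbon graph $t$ in $\Sigma^\circ\times[0,1]$ from $Y$ to $Y'$ defines a morphism $\Phi(t):Y\to Y'\otimes A$, which we view as a matrix over $A$. Stacking becomes matrix multiplication. Adding a vertical strand on the left becomes tensoring with the identity. On local graphs, $\Phi$ is the Reshetikhin–Turaev functor.

**(A2)** For the punctured disc, $A=\mathcal L$, and a $Y$-colored point moving once around the puncture gives $Q_Y$. Hence an annular neighborhood of any simple based loop $\gamma$ gives an algebra map $\iota_\gamma:\mathcal L\to A$. We orient and frame $\gamma$ accordingly, so that $\Phi(\gamma_Y)=\iota_\gamma(Q_Y)$. The closed curve $\gamma$ is sent to $-\iota_\gamma(\Omega)$.

**(A3)** The ordered product of the $\iota_\gamma$ over the generators is an isomorphism of objects $\mathcal L^{\otimes(2g+p)}\to A$. If $\Sigma^\circ=\Sigma_1^\circ\natural\Sigma_2^\circ$, then $\partial=\partial_1\partial_2$ as framed loops, and $A$ is the braided tensor product of $A_1$ and $A_2$. That is, $ba=\sum(R''\cdot a)(R'\cdot b)$ for $a\in A_1$ and $b\in A_2$.

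(Some of these sources define $A$ using all colors in $\mathcal C$. The result is the same, because cutting along the bands of the surface identifies both versions with $\mathcal O_q^{\otimes(2g+p)}$.)

**(A4)** The map $\mu=\iota_\partial$ is a quantum moment map:
$$\mu(h)\,a=\sum(h_{(1)}\cdot a)\,\mu(h_{(2)})\qquad(h\in\mathcal L,\ a\in A).$$
This expresses the fact that a strand running along the boundary commutes with every skein.

### 3.2 Two ideals

Put
$$B=A^u,\qquad I=\Lambda\cdot A,\qquad\mathfrak l=A\,\mu(\mathcal L^+).$$
Then $G$ acts on the algebra $B$, and $I$ is a $G$-stable ideal of $B$. The left ideal $\mathfrak l$ is a subobject of $A$. Also $\Phi(\mathcal K^\circ)\subset B^G$. Let $J^\circ\subset\mathcal K^\circ$ be the Jones–Wenzl ideal. Dragging an idempotent to the top shows that $J^\circ=\mathrm{ev}\circ\mathcal S(\mathbf1,P)$.

**Lemma 3.1.** *If $Y'$ is projective, then $\Phi:\mathcal S(Y,Y')\to\operatorname{Hom}(Y,Y'\otimes A)$ is bijective. Consequently $\Phi(J^\circ)=I^G$.*

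*Proof.* By bending endpoints we may assume $Y=\mathbf1$. The functor $\operatorname{Hom}(\mathbf1,Y'\otimes-)$ is exact and preserves direct sums. It therefore carries (3.1) to
$$\bigoplus_k\operatorname{Hom}(V^{\otimes k},Y')\otimes\mathcal S(\mathbf1,V^{\otimes k})\big/\sim,$$
which is $\mathcal S(\mathbf1,Y')$ by Yoneda's lemma. The last claim follows from (2.1). ∎

Let $w=(1\otimes\partial)\circ\mathrm{coev}-\mathrm{coev}\in\mathcal S(\mathbf1,V\otimes V)$. This is an arc running around the boundary, minus a short arc. The two arcs become isotopic in $\Sigma$, and their framings agree, as one sees on the sphere.

**Lemma 3.2.** *The kernel of the surjection $\mathcal K^\circ\to\mathcal K$ is $\mathcal S(V\otimes V,\mathbf1)\circ w$. The entries of $\Phi(w)$ generate the left ideal $\mathfrak l$.*

*Proof.* The kernel is spanned by differences of links related by sliding an arc across the removed disc. The slide takes place in a collar of the boundary, so it can be moved below the rest of the link. This proves the first claim. The entries of $\Phi(w)$ span the same space as those of $\mu(Q_V)-1$, and the entries of $Q_V-1$ generate $\mathcal L^+$ as a left ideal. ∎

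### 3.3 Classical holonomy

For a framed based loop $\gamma$, put $\mathbf F(\gamma)=\Phi(\gamma_{L(m)})\in\mathrm{Mat}_2(B)$. This is multiplicative in $\gamma$. Changing the framing multiplies it by a fourth root of unity, which is $1$ if $\eta=1$.

Changing a crossing between $L(m)$ and $V$ multiplies $\Phi$ by $\eta$. Hence the entries of $\mathbf F(\gamma)$ commute with a stated skein $a$ up to the sign $\eta^{\gamma\cdot a}$, where $\gamma\cdot a$ is the mod 2 intersection number.

Let $Z$ be the algebra of polynomials in the entries of the $\mathbf F(\gamma)$, for $\gamma$ a generator. If $\eta=-1$, we require even degree in each handle generator. Then $Z$ is central in $A$. By (A3) and (Q3),
$$Z=\mathcal O\big(\operatorname{Hom}(\pi_1\Sigma^\circ,SL_2)/\Gamma\big)$$
as a $G$-algebra, and $A$ is a finitely generated projective $Z$-module. For a handle its rank is $(\ell m^2)^2$.

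For $\rho:\pi_1\Sigma^\circ\to SL_2$, let $\mathfrak m_\rho\subset Z$ be its maximal ideal and put $A_\rho=A/\mathfrak m_\rho A$. In $A_\rho$ we have
$$\mathbf F(\gamma)=\rho(\gamma)\otimes e_\gamma .\tag{3.2}$$
For a generator, $e_\gamma^2=1$, and $e_\gamma=1$ if $\gamma$ is peripheral or $\eta=1$. For a general loop, $e_\gamma$ is the corresponding monomial in these elements, times a fourth root of unity independent of $\rho$.

Quantum traces are additive in exact sequences, and $[L(m)]=T_m([V])$ in the Grothendieck ring. So the closure of $\gamma$, threaded by $T_m$, satisfies
$$\Phi(T_m(\gamma))=(-1)^m\eta\operatorname{tr}\mathbf F(\gamma).\tag{3.3}$$

Cutting a handle along $\alpha$ gives a pair of pants. This factors the boundary of the handle as $\alpha\alpha'$, where the simple loops $\alpha$ and $\alpha'$ have the same closure. Applying (3.3) at a generic $\rho$ gives $e_{\alpha'}=e_\alpha$. Hence $\mathbf F(\partial_j)=\rho(\partial_j)$ for all $j$, and $\mu(\mathbf f)=\rho(\partial)$.

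It follows that $\mu$ extends to a map $U\to A_\rho$ when $\rho(\partial)_{11}\ne0$. This map factors through $u$ when $\rho(\partial)=1$, that is, when $\rho$ is a representation of $\pi_1\Sigma$. By (A4), the action map $A\otimes X\to X$ of an $A_\rho$-module $X$ is then $U$-linear.

**Lemma 3.3.** *For every subobject $\mathfrak b\subset A$ and every $\sigma\in G$,*
$$\sigma\big(B\cap(\mathfrak m_\rho A+\mathfrak b)\big)=B\cap(\mathfrak m_{\sigma\rho\sigma^{-1}}A+\mathfrak b).$$

*Proof.* By Nakayama's lemma there is a linear form $\tilde\sigma$ on $\mathcal O_q$ with $\tilde\sigma(1)=1$ and $\tilde\sigma(fh)=f(\sigma)\tilde\sigma(h)$ for $f\in\mathcal O(G)$. It acts on $A$ and preserves subobjects. It acts on $B$ as $\sigma$, and $\tilde\sigma(za)=\sigma(z)\tilde\sigma(a)$ for $z\in Z$. This gives one inclusion, and $\sigma^{-1}$ gives the other. ∎

## 4. Simple $A$-modules

The first lemma is Alekseev's isomorphism [A].

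**Lemma 4.1.** *Let $\Sigma^\circ=\Sigma_1^\circ\natural\Sigma_2^\circ$ and $\rho=(\rho_1,\rho_2)$, with $\rho(\partial_1)_{11}\ne0$. The formula*
$$\Psi(ab)=\sum a\,\mu_1(R'')\otimes R'\cdot b$$
*defines an algebra isomorphism $A_\rho\to A_{1,\rho_1}\otimes A_{2,\sigma\rho_2\sigma^{-1}}$ for some $\sigma\in G$, and $\Psi\mu=(\mu_1\otimes\mu_2)\Delta$. On $B_2$ the map $\Psi$ is the action of $\sigma$. The element $\sigma$ is diagonal if $\rho(\partial_1)$ is diagonal, and is $1$ if $\rho(\partial_1)=1$.*

*Proof.* Since $A_2$ is even, only integer powers of $K$ occur in $R''$. So the formula defines a linear automorphism of $A_{1,\rho_1}\otimes A_2$. The identity $(\Delta\otimes1)R=R_{13}R_{23}$ shows that it is multiplicative on $A_2$. The identity $(1\otimes\Delta)R=R_{13}R_{12}$ and (A4) show that it respects the cross relation in (A3).

Since $Q_V$ is a morphism, $\Psi$ sends $\mu_2(Q_V)$ to $R_{01}^{-1}Q_{02}R_{01}$, where the index $0$ refers to $V$. Hence it sends $\mu(Q_V)=\mu_1(Q_V)\mu_2(Q_V)$ to $R_{10}Q_{02}R_{01}=(1\otimes\Delta)Q_V$.

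On a $G$-module, only $K^{\pm m}$ and $F^m$ occur in $R''$, and these are scalars in $A_{1,\rho_1}$. The resulting operator is natural and compatible with tensor products, so it is an element $\sigma\in G$. The last assertions follow from the shape of $\mathbf f$. ∎

Part (a) of the next lemma is due to [GJS] in odd order. We give a direct proof for all orders.

**Lemma 4.2.** *Let $\Sigma^\circ$ be a handle and suppose $\rho(\partial)_{11}\ne0$. Put $a=\rho(\alpha)$.*

*(a) $A_\rho=\operatorname{End}(W)$ with $\dim W=\ell m^2$.*

*(b) Suppose $a_{11}\ne0$ and $\operatorname{tr}a\ne\pm2$. Over the pair of pants obtained by cutting along $\alpha$, we have $W=\bigoplus M\otimes M'$. Here $M$ runs once over the $\ell$ simple $U$-modules with $\mathbf f\in\{a,\eta a\}$, and $M'$ is simple with the same value of $\Omega$ as $M$.*

*Proof.* First assume $a_{11}\ne0$ and $\operatorname{tr}a\notin\{0,\pm2\}$. Let $W$ be a simple $A_\rho$-module, viewed as a $U$-module through $\iota_\alpha$. Write $\operatorname{tr}a=\lambda^m+\lambda^{-m}$. The eigenvalues of $\Omega$ on $W$ lie among the $\ell$ distinct numbers $q^j\lambda+q^{-j}\lambda^{-1}$, $j\in\mathbb Z/\ell$. Let $n_j$ be their multiplicities.

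Add a vertical $V$-strand, and consider the two parallel copies of the closed curve $\alpha$ on either side of it. They act on $V\otimes W$ as $-1\otimes\Omega$ and $-\Delta(\Omega)$. An isotopy of the surface carries one copy to the other. Since $\alpha$ does not separate, the marked point can then be returned to its place without crossing the curve. So the two operators are conjugate by a braid.

By (Q4), $2n_j=n_{j-1}+n_{j+1}$. Hence all the $n_j$ are equal.

By Lemma 4.1 for the pair of pants, $W$ is a $U\otimes U$-module on which the two Casimirs agree. Hence $n_j\ge m^2$. As $\dim A_\rho=(\ell m^2)^2$, equality holds. This proves (a) and (b) for such $\rho$.

The locus where $A_\rho$ is not a matrix algebra is cut out by the determinant of $A\otimes_ZA^{op}\to\operatorname{End}_ZA$, so it is a hypersurface. Inside $\{\rho(\partial)_{11}\ne0\}$, we have shown that it lies in a hypersurface defined by $\rho(\alpha)$ alone. By symmetry it also lies in one defined by $\rho(\beta)$ alone. Therefore it is empty there, which proves (a).

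Finally, (b) extends to $\operatorname{tr}a=0$ because multiplicities are locally constant in a family of modules over semisimple algebras. ∎

Call $\rho$ *good* if $\rho(\partial_1\cdots\partial_j)_{11}\ne0$ for all $j$. A generic conjugate of any $\rho$ is good. So is any $\rho$ for which all $\rho(\partial_j)$ are diagonal. Let $\mathfrak b_{\mathbf v}\subset A$ be the ideal generated by the $\iota_{\delta_i}(\mathfrak i_{v_i})$. It is a subobject.

**Proposition 4.3.** *For good $\rho$, the simple $A_\rho$-modules $X(\rho,\mathbf v)$ are indexed by the labellings of $\rho$, and $\operatorname{Ann}X(\rho,\mathbf v)=\mathfrak m_\rho A+\mathfrak b_{\mathbf v}$. As a $U$-module, $X(\rho,\mathbf v)$ is a tensor product of $g$ handle modules $W$ and of simple $U$-modules with labels $v_i$. In particular its dimension is $\ell^gm^{2g}\prod d_i$.*

*Proof.* Iterate Lemma 4.1, then apply Lemma 4.2 and (Q4). For the annihilator, note that $\Psi$ carries $A_1\mathfrak i$ onto $A_1\otimes\mathfrak i$ for every subobject $\mathfrak i\subset A_2$. ∎

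This parametrization does not depend on the standard system. Indeed, in (3.2) every simple loop has $e_\gamma^2=1$, because $\det\mathbf f=1$, and every peripheral one has $e_\gamma=1$, by (3.3). Also $\mathfrak i_v$ is spanned by entries of skeins, by Lemma 3.1. Dragging their endpoints along a path shows that $\mathfrak b_{\mathbf v}$ is independent of the choice of the loops $\delta_i$.

## 5. Proof of Theorem A

### 5.1 Construction

Let $\rho$ be a good representation of $\pi_1\Sigma$, and let $X=X(\rho,\mathbf v)$. Define
$$\mathcal H(\rho,\mathbf v)=\Lambda X\subset X^u .$$
The action of $B$ on $X$ commutes with $u$, so it preserves $\mathcal H$ and $X^u$. Since $\mathfrak l$ kills $X^u$, Lemma 3.2 shows that $\mathcal K^\circ$ acts on both through $\mathcal K$.

By (A2), $\delta_i$ acts by $-z_i$. By [FKL1], the rest of the center is generated by the products $\prod T_m(\gamma_j)$ over the components of a multicurve. If $\eta=-1$, the multicurve must vanish in $H_1(\bar\Sigma;\mathbb Z/2)$. By (3.3), such a product acts by $\prod\operatorname{tr}\rho(\gamma_j)$, times a root of unity independent of $\rho$. If $\eta=1$, then $T_m(\gamma)$ acts by exactly $-\operatorname{tr}\rho(\gamma)$. This is the assertion about shadows.

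For $a\in A$ and $\xi\in X^u$ we have $(\Lambda\cdot a)\xi=\Lambda(a\xi)$. In particular $IX^u=\mathcal H$. Since $A\to\bigoplus_{\mathbf v}\operatorname{End}X(\rho,\mathbf v)$ is onto, so is
$$I\longrightarrow\bigoplus_{\mathbf v}\operatorname{End}\mathcal H(\rho,\mathbf v).\tag{5.1}$$

A left ideal of a matrix algebra is the annihilator of its common kernel. So the annihilator of $X^u$ in $A$ is $\mathfrak m_\rho A+\mathfrak b_{\mathbf v}+\mathfrak l$. The annihilator of $\mathcal H$ in $B$ is therefore
$$\mathfrak a_{\rho,\mathbf v}=\{b\in B:\ bI\subset\mathfrak m_\rho A+\mathfrak b_{\mathbf v}+\mathfrak l\}.$$
By Lemma 3.3, $\sigma\mathfrak a_{\rho,\mathbf v}=\mathfrak a_{\sigma\rho\sigma^{-1},\mathbf v}$.

Hence $S_\rho$ acts on $B/\mathfrak a_{\rho,\mathbf v}=\operatorname{End}\mathcal H$, fixing the image of $\mathcal K$. This is the required projective action on $\mathcal H$. The same identity shows that conjugate good representations give isomorphic data. So $\mathcal H(\rho,\mathbf v)$ is defined for every $\rho$.

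### 5.2 Irreducibility and distinctness

Take finitely many semisimple $\rho$, inequivalent under $G$ and $\Gamma$. Their orbits $G/S_\rho$ are closed and disjoint. Restrict the equivariant $Z$-module $I$ to their union and take $G$-invariants. Since $G$ is reductive, we get a surjection
$$I^G\to\bigoplus_\rho(I/\mathfrak m_\rho I)^{S_\rho}.$$
Each $S_\rho$ is reductive as well. So (5.1) and Lemma 3.1 give a surjection
$$J\longrightarrow\bigoplus_{\rho,\mathbf v}\big(\operatorname{End}\mathcal H(\rho,\mathbf v)\big)^{S_\rho}=\bigoplus_{\rho,\mathbf v,\tau}\operatorname{End}\operatorname{Hom}_{\tilde S_\rho}\big(\tau,\mathcal H(\rho,\mathbf v)\big).$$
Thus the modules of type 2 are irreducible, pairwise non-isomorphic, and not killed by $J$. Each $\mathcal H(\rho,\mathbf v)$ is a direct sum of them.

### 5.3 Simple modules not killed by $J$

Let $\mathcal N$ be a simple $\mathcal K$-module with $J\mathcal N\ne0$. Write $\mathcal N=\mathcal K^\circ/\mathfrak n$ for a left ideal $\mathfrak n$, and put
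$$M=A\big/\big(\mathfrak l+A\,\Phi(\mathfrak n)\big).$$

We claim that $M\ne0$. Otherwise, right multiplication by $\Phi(w)$ and by finitely many $\Phi(n_j)$, with $n_j\in\mathfrak n$, defines a surjection in $\mathcal C$:
$$A\otimes(V\otimes V)^*\ \oplus\ A^{\oplus k}\longrightarrow A.$$
Apply the exact functor $\operatorname{Hom}(\mathbf1,P\otimes-)$. By Lemma 3.1, every $t\in\mathcal S(\mathbf1,P)$ can then be written as $t_0w+\sum t_jn_j$. Composing with $\mathrm{ev}$ and using Lemma 3.2 gives $J^\circ\subset\mathfrak n$. As $J^\circ$ is a two-sided ideal, it kills $\mathcal N$. This is a contradiction.

The module $M$ is finitely generated over $Z$. Its annihilator in $Z$ is $G$-stable and contains the entries of $\mu(\mathbf f)-1$. So its support contains a closed orbit of representations of $\pi_1\Sigma$. Choose a good $\rho$ in this orbit. It is semisimple, and $M/\mathfrak m_\rho M$ has a simple quotient $X=X(\rho,\mathbf v)$.

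The image $\xi\in X$ of $1\in A$ is nonzero, lies in $X^u$, and is killed by $\mathfrak n$. Therefore
$$\mathcal N\cong\mathcal K\xi=J\xi\subset IX^u=\mathcal H(\rho,\mathbf v),$$
so $\mathcal N$ is of type 2.

### 5.4 Simple modules killed by $J$

This step is essentially known; compare [Si]. First let $p\ge1$. Then $\Sigma\times[0,1]$ is a handlebody of genus $b=2g+p-1$, bounded by the double of $\Sigma$. By [BHMV], links in the handlebody span the TQFT space of the double, and $J$ maps to zero. By the splitting theorem, this space is $\bigoplus_{\mathbf k}\operatorname{End}V_\ell(\bar\Sigma;\mathbf k)$. So the untwisted WRT representations are irreducible and distinct.

Suppose $\eta=1$. Each $T_m(\gamma)$ is central and has square $4$ modulo $J$, by (6.1) below. Twisting by $\chi$ multiplies it by $\chi(\gamma)$. Also $T_m(\delta_i)=-2$ on the untwisted modules, and there the value of $\delta_i$ determines $k_i$. So all the twists are distinct too.

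In both cases the Verlinde formula shows that the squares of the dimensions of the WRT representations add up to
$$\Big(\frac m2\Big)^{b-1}\sum_{k=1}^{m-1}\sin(\pi k/m)^{2-2b}.$$
This is the number of admissible colorings of a trivalent spine of the handlebody by $\{0,\dots,m-2\}$. These colorings span $\mathcal K/J$, because the Jones–Wenzl idempotent generates all negligible Temperley–Lieb morphisms [GW]. Hence $\mathcal K/J$ has no other simple modules.

If $p=0$, then $\mathcal K$ is a quotient of the algebra of the once-punctured surface in which $\delta_1=-q-q^{-1}$. This forces $k_1=0$. Theorem A is proved. ∎

## 6. Proof of Theorem B

### 6.1 Projectivity and a trace formula

**Lemma 6.1.** *Let $\rho$ be a good representation of $\pi_1\Sigma$ with some trace different from $\pm2$. Then $X(\rho,\mathbf v)$ is a projective $u$-module. This applies to every non-central semisimple $\rho$.*

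*Proof.* Let $C(y)$ be the polynomial with $C([V])=[St]$. Then
$$T_m(y)^2-4=(y^2-4)\,C(y)^2.\tag{6.1}$$
So any knot $\gamma$ threaded by $T_m^2-4$ lies in $J^\circ$. By (3.3) it acts on $X$ as the scalar $\pm(\operatorname{tr}\rho(\gamma))^2-4$. If $\operatorname{tr}\rho(\gamma)\ne\pm2$, then $\gamma$ or $\gamma^2$ has trace of absolute value different from $2$. Thus $\mathrm{id}_X\in\Lambda\cdot\operatorname{End}X$, and $X$ is projective by Higman's criterion. ∎

**Lemma 6.2.** *Let $X$ be a finite-dimensional projective $u$-module, and let $x\in\mathbb C^*$ with $x^{2m}\ne1$. Let $\phi$ be an operator on $X$ with $\phi K=K\phi$, $\phi E=x^2E\phi$ and $\phi F=x^{-2}F\phi$. Then*
$$\operatorname{tr}(\phi|X^u)=\frac1m\sum_{j=0}^{m-1}\frac{\operatorname{tr}(\phi K^j)}{[m]^2(xq^j)} .$$
*In particular, if $X$ is graded by even integers with $K=q^{\deg}$, then $\operatorname{ch}X^u=\langle\operatorname{ch}X/[m]^2\rangle$.*

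*Proof.* We prove the second statement first. An indecomposable graded projective has character $x^{mn}[m]$ or $x^{mn}[m](x^a+x^{-a})$, with $1\le a\le m-1$. It has a nonzero invariant exactly when $a=m-1$ and $n$ is even. The invariants are then one-dimensional, of degree $mn$. Now
$$\frac{x^{mn}(x^a+x^{-a})}{[m]}=\frac{x^{m(n+1)}}{x^{2m}-1}\big(x^{a+1}-x^{-a-1}-x^{a-1}+x^{1-a}\big).$$
Its average is $x^{mn}$ in that case and $0$ otherwise. The average of $x^{mn}/[m]$ is $0$.

For the first statement, choose such a grading and write $\phi=x^{\deg}\psi$ with $\psi\in\operatorname{End}_uX$. Both sides depend only on the degree zero part of $\psi$. On degree zero endomorphisms, both are trace functionals that vanish on nilpotent elements. They agree on idempotents by the second statement, so they are equal. ∎

### 6.2 Diagonal $\rho$

Let $W_0=U/(E^m,F^m,K^\ell-1)$, regarded as a quotient of the object $\mathcal L$. Its character is $\ell[m]^2$.

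**Lemma 6.3.** *For a handle with central $\rho$, we have $W\cong W_0$ as a graded $u$-module. For a handle with diagonal $\rho$, the module $W$ has a grading compatible with the weights of $A$, with $K=q^{\deg}$ and character $\ell[m]^2$.*

*Proof.* Embed the handle in the boundary of a solid torus with longitude $\beta$. The stated skein module of the solid torus is an $A$-module in $\mathcal C$. It is free of rank one over $\iota_\beta(\mathcal L)$, on the empty skein. The empty skein is killed by $w$, hence by $\mathfrak l$. By (A4), the action of $\mathcal L$ through $\mu$ therefore agrees with its action coming from $\mathcal C$.

Dividing by the ideal of $Z$ that sets $\rho(\beta)=1$ makes $W_0$ an $A$-module of dimension $\ell m^2$. It is simple by Lemma 4.2. Its $Z$-character is fixed by $G$, so it is central. Sign twists, which fix $\mu$, give the other central points.

For diagonal $\rho$, the matrix algebra $A_\rho$ is graded. So $W$ is graded, uniquely up to shift. Up to shift, its character is locally constant in $\rho$, and the diagonal $\rho$ form a connected family. So we can take the character to be $\ell[m]^2$. By (A4), $K=\lambda q^{\deg}$ for a scalar $\lambda$, and $\lambda^m=1$. By continuity $\lambda=1$. ∎

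Now let $\rho$ be diagonal on $\Sigma$. The factor of $X$ at the $i$-th puncture has character $[d_i]$, with $K=\lambda_iq^{\deg}$. The map $\Psi$ preserves weights. After a shift by $s$, the module $X$ is thus graded by even integers, with $K=q^{\deg}$ and
$$\operatorname{ch}X=x^s[m]^2f_{\mathbf v}.\tag{6.2}$$
The torus of $G$ acts on $\mathcal H$ through this grading. If $\rho$ is not central, Lemmas 6.1 and 6.2 give the formula in B(2).

### 6.3 Irreducible $\rho$

We must show that $\dim\mathcal H=\dim X/m^3$. Let $p'$ be the number of punctures with non-central monodromy.

*Step 1.* We prove this whenever $p'\ge2$, $2g-2+p'\ge1$, and $\rho$ has a trace different from $\pm2$. Irreducibility is not assumed here.

The representations that agree with $\rho$ at its central punctures form a copy of $SL_2^{2g+p'-1}$. Let $\mathcal R$ be the open subset of those that are good, have a trace different from $\pm2$, and are non-central at the other $p'$ punctures. It contains diagonal representations. Keep the labels at the central punctures fixed. The choices of the remaining labels form a finite flat cover of $\mathcal R$, and each irreducible component of this cover maps onto $\mathcal R$.

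Over the cover, the algebras $A/\operatorname{Ann}X$ form a bundle of matrix algebras. So locally $X$ is a continuous family of projective $u$-modules. The number $\dim\Lambda X=\dim X^u$ is then both lower and upper semicontinuous. We may therefore compute it at a diagonal point, where it is $\langle x^sf_{\mathbf v}\rangle(1)$.

The even Laurent polynomial $x^sf_{\mathbf v}$ is divisible by $[m]$, so it vanishes at all $2m$-th roots of unity except $\pm1$. The value is thus $f_{\mathbf v}(1)/m=\dim X/m^3$.

*Step 2.* Step 1 covers irreducible $\rho$ with $p'\ge2$. Now let $p'\le1$. Then the restriction of $\rho$ to the union of the handles is irreducible.

Some nonseparating simple curve there has trace different from $\pm2$. To see this, choose $2g$ generators any two of which span a one-holed torus. If $a$, $b$ and all $a^kb$ have trace $\pm2$, then $a$ and $b$ commute. So if there were no such curve, the image would be abelian.

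Take such a curve as $\alpha$ in the first handle, and cut along it. By Lemma 4.2(b), $X$ is a direct sum of $\ell$ simple modules for a surface of genus $g-1$ with $p'+2$ non-central punctures. Step 1 applies to each summand, unless $g=1$ and $p'=0$.

*Step 3.* If $g=1$ and $p'=0$, then $\rho(\alpha)$ and $\rho(\beta)$ anticommute. We may assume $\rho(\alpha)=\rho(\alpha')=\operatorname{diag}(\mathbf i,-\mathbf i)$. The $\ell$ summands are then diagonal. In each, the two new punctures have the same parameter $\lambda$, and $\lambda$ runs over a coset of $\langle q\rangle$.

Hence $s$ runs over all residues mod $2m$ of the prescribed parity, each $\ell/m$ times. Summing $\langle x^s\prod[d_i]\rangle(1)$ gives $(\ell/m)\prod d_i=\dim X/m^3$.

### 6.4 Central $\rho$

For $\eta=1$ the next lemma is Ostrik's theorem [O]. We give a short proof for all orders, borrowing his final duality argument.

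**Lemma 6.4.** *In $\mathcal C$, the object $W_0$ is the direct sum of a projective object and*
$$\bigoplus_{k\text{ a color}}\ \ \bigoplus_{0\le i\le\min(k,\,m-2-k)}\Big(L(2i)^{\oplus2}\oplus L(2m-2-2i)\Big).$$

*Proof.* Let $\bar U=U/(E^m,F^m,K^{2m}-1)$. Its blocks are the generalized eigenspaces $\bar U_z$ of $\Omega$, and they are subobjects. Two of them are isomorphic to $St\otimes St$. The other $m-1$ can be indexed by $d=1,\dots,m-1$ so that their simple modules have dimensions $d$ and $m-d$. The non-simple blocks of $W_0$ are those with $d=k+1$ for a color $k$.

Fix a non-simple block $\bar U_z$. On each of its indecomposable projective modules, $\Omega-z$ maps the top onto the socle. From the regular representation, its character is
$$2[m]^2=2\sum_{0\le2i\le m-1}\operatorname{ch}P(2i),\qquad\text{where }P(m-1)=St.$$

The block is self-dual in $\mathcal C$. Indeed, $\bar U$ is unimodular, so one of its integrals gives an $\operatorname{ad}(u)$-invariant Frobenius form. This form is also $G$-invariant, because all weights of $\bar U$ have absolute value less than $2m$.

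Fix $i$ with $2i\le m-2$. Let $Y$ be the component of $\bar U_z$ in the block of $\mathcal C$ containing $L(2i)$. It has the character of $P(2i)^{\oplus2}$.

Put $n=m-1-i$. Inside $\mathcal L$, the matrix coefficients $\bigoplus_{j\le n}L(j)\otimes L(j)$ form a tilting module that contains $P(2i)$. Its highest weight vectors of weight $2i$ form a space of dimension $n-i+1$, with basis $\Omega^jE^i$ for $j\le n-i$. So the socle of this $P(2i)$ is generated by $f(\Omega)E^i$, for a nonzero polynomial $f$ of degree at most $m-1-2i$.

Suppose $i<\min(d,m-d)$, and let $M$ be a simple $\bar U_z$-module of the smaller dimension. The object $\operatorname{End}M$ is semisimple, so $f(\Omega)E^i$ maps to zero in it. But $E^i\ne0$ on $M$, so $f(z)=0$. This happens for $m-1-2i$ blocks. Hence these values of $z$ are all the roots of $f$, and they are simple roots.

In every non-simple block we have $(\Omega-z)E^i\ne0$, because $i<\max(d,m-d)$. So $P(2i)$ always embeds in $Y$. There are two cases.

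- If $f(z)\ne0$, multiplying by $\Omega-z$ gives a second copy with independent socle. Then $Y$ is projective.
- If $f(z)=0$, the copy of $L(2i)$ generated by $E^i$ splits off, since it maps injectively to $\operatorname{End}M$. So $Y=P(2i)\oplus L(2i)\oplus Y'$. Here $Y'$ is self-dual, with the two distinct composition factors $L(2i)$ and $L(2m-2-2i)$. It is therefore their direct sum. ∎

Now let $\rho$ be central. Up to a twist by $\mathbb C_{\pm1}$ and the shift by $s$, we have $X=W_0^{\otimes g}\otimes\bigotimes L(d_i-1)$. By Lemma 6.4, $X$ is the sum of a projective $u$-module and a semisimple one $X'$. Since $\Lambda X'=0$, Lemma 6.2 and (6.2) give
$$\operatorname{ch}\mathcal H=\langle x^sf_{\mathbf v}\rangle-\langle\operatorname{ch}X'/[m]^2\rangle .$$

Put $y=x^m+x^{-m}$. In the fusion ring, put
$$N=\Big(\sum_{k\text{ a color}}L(k)^2\Big)^g\prod_iL(d_i-1).$$
The class of $X'$ is $x^sN(2+\Pi y)^g$.

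Let $\operatorname{coef}$ denote the coefficient of the unit in the fusion ring. We have
$$\frac{[k+1]}{[m]^2}=\frac{x^{k+2}+x^{-k-2}-x^k-x^{-k}}{y^2-4}.$$
For $k\le m-2$, the terms of the numerator whose exponents are divisible by $m$ add up to $\operatorname{coef}((\Pi y-2)L(k))$. Since $(\Pi y-2)(\Pi y+2)=y^2-4$, we obtain
$$\langle\operatorname{ch}X'/[m]^2\rangle=\big\langle x^s\operatorname{coef}\big(N(2+\Pi y)^{g-1}\big)\big\rangle=\operatorname{coef}(N\Pi^{s/m})\,\big\langle x^s(2+y)^{g-1}\big\rangle .$$
The last step uses that averaging keeps the part even in $y$ when $s=0$, and the part odd in $y$ when $s=m$. The Verlinde formula gives $\operatorname{coef}(N\Pi^{s/m})=\nu$.

A projective representation of $G$ is determined by its torus weights. This proves B(3).

### 6.5 Disconnected stabilizers

These occur only for $\eta=-1$. If $\rho$ is irreducible, then $S_\rho$ embeds in $\Gamma$, so it is $1$, $\mathbb Z/2$ or $(\mathbb Z/2)^2$. If $\rho$ is diagonal and non-central, then $S_\rho$ is the torus or its normalizer.

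**Lemma 6.5.** *If $\sigma\rho\sigma^{-1}=\chi\rho$ with $1\ne\chi\in\Gamma$, then $\sigma$ has trace zero on $\mathcal H$.*

*Proof.* Choose a generator $\gamma$ with $\chi(\gamma)=-1$. Then $\sigma$ anticommutes with $\rho(\gamma)$, so we may assume $\sigma=\operatorname{diag}(\mathbf i,-\mathbf i)$. All $\rho(\partial_j)$ are then diagonal, so $\rho$ is good. As $\operatorname{tr}\rho(\gamma)=0$, the module $X$ is projective.

Take $x$ with $x^{2m}=-1$. The automorphism $x^{\deg}$ of $A$ acts on $B$ as $\sigma$ and preserves $\operatorname{Ann}X$. So on $\operatorname{End}X$ it is conjugation by an operator $\phi$. The invertible element $e_\gamma$ anticommutes with $\phi$ and commutes with $K$. Hence all $\operatorname{tr}(\phi K^j)$ vanish, and Lemma 6.2 applies. ∎

This settles the case $S_\rho=\mathbb Z/2$.

Next suppose $\rho$ is diagonal and $S_\rho$ contains the normalizer of the torus. Then all $\rho(\delta_i)$ are central, so $s\in\{0,m\}$ and $(-1)^{s/m}=\prod\omega_i$. The polynomial $x^{-s}\operatorname{ch}\mathcal H$ is symmetric under $x\mapsto x^{-1}$. So a reflection sends $\mathcal H_j$ to $\mathcal H_{s/m-j}$. Together with Lemma 6.5, this completes B(2).

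For $S_\rho=(\mathbb Z/2)^2$, Lemma 6.5 reduces B(1) to the following statement.

**Lemma 6.6.** *Suppose $S_\rho$ contains a Klein four-group $\langle\sigma,\sigma'\rangle$, and $\mathcal H\ne0$. Then the commutator of lifts of $\sigma$ and $\sigma'$ to $GL(\mathcal H)$ is $\prod\omega_i$.*

*Proof.* All $\rho(\delta_i)$ commute with $\sigma$ and $\sigma'$, so they are central. Let $\varepsilon$ be the commutator times $\prod\omega_i$. For reducible $\rho$, the rule $j\mapsto s/m-j$ shows that $\varepsilon=1$.

*Multiplicativity.* Let $\Sigma^\circ=\Sigma_1^\circ\natural\Sigma_2^\circ$, with $\rho(\partial_1)=1$ and $\mathcal H_1,\mathcal H_2\ne0$. By Lemma 4.1, $B_1\otimes B_2$ acts factorwise on $X=X_1\otimes X_2$. The annihilator of $X_1^u\otimes X_2^u$ in $A$ is
$$\mathfrak m_\rho A+\mathfrak b_{\mathbf v}+\mathfrak l+A\mu_1(\mathcal L^+).$$
As in §5.1, it follows that the annihilator in $B$ of
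$$\mathcal H_1\otimes\mathcal H_2=I_1I_2(X_1^u\otimes X_2^u)\subset\mathcal H$$
is $S_\rho$-stable. So this subspace is $S_\rho$-stable. The action on it implements the action on $B_1\otimes B_2$, so it is the tensor product action. Hence $\varepsilon=\varepsilon_1\varepsilon_2$.

*Reduction to one case.* Add two handles with trivial holonomy and two punctures with label $(1,2)$. Any reducible piece that contains these two handles has $\mathcal H\ne0$. This follows from Lemma 6.2, since $W_0^{\otimes2}$ has $St^{\otimes4}$ as a summand. In particular the addition does not change $\varepsilon$.

Let $\chi,\chi'\in\Gamma$ correspond to $\sigma,\sigma'$, and choose handles adapted to these classes.

- If $\chi\cup\chi'=0$, we can arrange that $\chi'$ is trivial on the first handle and $\chi$ is trivial on the rest. Both pieces are then reducible, so $\varepsilon=1$.
- Otherwise, we can arrange that $\rho$ is central outside the first handle. We split off that handle together with one of the new punctures.

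It remains to treat the once-punctured torus with anticommuting holonomies and label $(1,2)$. Here $\dim\mathcal H=4$.

*The last case.* The presentation in [BP] (see also [Y]) shows that this skein algebra has a one-dimensional representation sending the curves of slopes $0,1,\infty$ to $\zeta+\zeta^{-1}$. It sends $\delta_1$ to $-q^2-q^{-2}$. Since $T_m(\zeta+\zeta^{-1})=0$, this representation is of type 2, with anticommuting holonomies. Its label is $(1,2)$ or $(-1,m-2)$.

In Step 3 of §6.3, the curve $\alpha$ acts on the summand with parameter $\lambda$ by $\lambda+\lambda^{-1}$. So a summand with $\lambda=\zeta^{\pm1}$ must contribute. For the label $(-1,m-2)$, such a summand has $s=m\pm1$, and $\langle x^{m\pm1}[m-2]\rangle=0$. So the label is $(1,2)$.

Thus $\mathcal H$ has a one-dimensional multiplicity space. If the lifts anticommuted, the only multiplicity space would have dimension two. So $\varepsilon=1$. ∎

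Theorem B is proved. ∎

## 7. The corollaries

*Proof of Corollary C.* Specialize Theorem B. The WRT representation has trivial shadow [BW3], so its twists give exactly one WRT representation over each central character.

It remains to see which multiplicities at a central character are nonzero. For $j>r$ we have $\dim\mathcal H_j\le N_j=0$. On the other hand, the object $X=W_0^{\otimes g}$ has $St^{\otimes2g}$ as a summand. So the $G$-module $\Lambda X$ contains a $G$-module with character $\langle[m]^{2g-2}\rangle$. Hence
$$\dim\mathcal H_j-\dim\mathcal H_{j+1}\ge(N_j-N_{j+1})/m^g .$$
This is positive for $0\le j\le r$, because $[m]^{2g-2}$ is strictly unimodal. ∎

*Proof of Corollary D.* Put $e=2g-2+p$. By [FKL1, FKL2], the Azumaya locus is open, and consists of the central characters of irreducible representations of dimension $\ell^gm^{e-1}$. WRT representations have dimension at most $(m-1)^{3g-3+p}$, which is smaller. For irreducible $\rho$, the claim follows from B(1).

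For diagonal non-central $\rho$, each $\dim\mathcal H_j$ is at most a coefficient of $\ell^g[m]^e$. The polynomial $[m]^e$ has $e(m-1)+1\ge2m$ consecutive nonzero coefficients. So each class of its exponents mod $2m$ contains at least two of them, and they add up to $m^{e-1}$. Each coefficient is therefore less than $m^{e-1}$, and these points are not Azumaya.

Points with central $\rho$ are limits of such points, so they are not Azumaya either. ∎
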